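\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\bd}{\partial_\infty}
\newcommand{\Gt}{\operatorname{G}_2'}
\newcommand{\inp}[1]{\langle #1\rangle}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}

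\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{maintheo}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{The sharp dimension bound for Anosov representations\\ into $\Gt$ and $\PO(4,3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P_3$ be the stabilizer in $\PO(4,3)$ of a maximal isotropic subspace. We prove that a group with a $P_3$-Anosov representation into $\PO(4,3)$ has virtual cohomological dimension at most $2$. The same bound follows for $P_\alpha$-Anosov representations into the split exceptional group $\Gt$, where $\alpha$ is the short simple root, as conjectured by K.~Li. Both bounds are optimal. They cannot be deduced from transversality of the limit set alone, because the flag manifolds involved contain transverse $3$-spheres. The proof embeds the limit set in $\R^3$ and uses the divergence theorem to show that it encloses no volume.
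\end{abstract}

\section{Introduction}

Since the work of Labourie \cite{Lab} and Guichard--Wienhard \cite{GW}, Anosov representations have served as the higher rank counterpart of convex cocompact representations. A basic problem is to decide which word hyperbolic groups $\Ga$ admit a $P$-Anosov representation into a given Lie group $G$, and first of all how large their dimension can be.

A $P$-Anosov representation embeds the Gromov boundary $\bd\Ga$ in $G/P$ as a set of pairwise transverse flags. The usual way to restrict $\Ga$ is to study the topology of such sets \cite{CT,Tso,Dey,DGR}. In many dimensions $d$, this has given a positive answer to Sambarino's question of whether Borel Anosov subgroups of $\SL_d(\R)$ are virtually free groups or surface groups. The method has a limit: Evans and Riestenberg \cite{ER} found transverse $3$-spheres in the full flag manifolds of $\Gt$ and of $\PO(4,3)$. For these two groups, transversality is therefore compatible with virtual cohomological dimension $3$ and $4$.

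We show that neither value occurs. Write $P_k$ for the stabilizer in $\PO(4,3)$ of an isotropic $k$-plane of $\R^{4,3}$.

\begin{maintheo}
Let $\Ga$ be a word hyperbolic group. If there is a $P_3$-Anosov representation $\rho:\Ga\to\PO(4,3)$, then $\vcd(\Ga)\leq 2$. Equivalently, $\bd\Ga$ has topological dimension at most $1$.
\end{maintheo}

Throughout, $\vcd(\Ga)$ means the virtual cohomological dimension of the linear group $\rho(\Ga)$, which is the quotient of $\Ga$ by a finite subgroup. Under the same hypothesis, Guichard and Wienhard proved $\vcd(\Ga)\leq 4$ \cite[Prop.~8.3]{GW}. The closest earlier result is that of Li \cite{Li}, who obtained $\vcd(\Ga)\leq 3$ when $\rho$ is in addition $P_1$-Anosov. His argument concerns limit sets of the maximal dimension $3$. The main task here is to exclude limit sets of dimension $2$, which need not be manifolds.

\paragraph{The exceptional Lie group $\Gt$.}
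Let $\Gt<\PO(4,3)$ be the split real form of $\operatorname{G}_2$, with short simple root $\alpha$. Li deduced from his theorem that $P_\alpha$-Anosov subgroups of $\Gt$ have virtual cohomological dimension at most $3$, and he conjectured that $3$ is not attained \cite[\S1]{Li}. We confirm this.

\begin{coro}\label{coro:g2}
A group with a $P_\alpha$-Anosov representation into $\Gt$ has virtual cohomological dimension at most $2$.
\end{coro}

Cocompact lattices of the principal $\PSL_2(\R)<\Gt$ are Borel Anosov in both $\Gt$ and $\PO(4,3)$. So the Main Theorem and Corollary~\ref{coro:g2} are optimal. In particular, no closed aspherical $3$-manifold group has such a representation, and no transverse sphere of dimension at least $2$ in the full flag manifold of either group is the limit set of a Borel Anosov subgroup. We also obtain the dimension bound predicted by Sambarino's question for orthogonal representations of dimension seven.

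\begin{coro}\label{coro:sl7}
If a Borel Anosov subgroup of $\SL_7(\R)$ preserves a nondegenerate quadratic form, then its virtual cohomological dimension is at most $2$.
\end{coro}

\paragraph{Clifford--Klein forms.}
Let $\Hyp^{4,2}=\PO(4,3)/H$ be the space of negative lines in $\R^{4,3}$. Kobayashi's space form conjecture \cite{Kob} predicts that it has no compact quotient. This is the smallest signature left open by Kassel, Morita and Tholozan \cite{KMT}. Li \cite{Li} excluded compact quotients by subgroups of $\Gt$.

Let $\mu$ denote the Cartan projection. Following Kassel and Tholozan \cite{KT}, a finitely generated subgroup $\Ga$ is \emph{sharply embedded} with respect to $H$ if the distance from $\mu(\ga)$ to $\mu(H)$ grows at least linearly in the word length of $\ga$. They proved that a discrete group acting properly and cocompactly on $\Hyp^{4,2}$ is sharply embedded. Such a group would have virtual cohomological dimension $4$.

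\begin{coro}\label{coro:h42}
Every subgroup of $\PO(4,3)$ that is sharply embedded with respect to $H$ has virtual cohomological dimension at most $2$. In particular, $\Hyp^{4,2}$ has no compact quotient.
\end{coro}

Kannaka and Kobayashi \cite{KK} ask which homogeneous spaces admit proper actions of Zariski dense groups of cohomological dimension greater than $2$. For $\Hyp^{4,2}$, there is no sharply embedded example.

Our argument is specific to signature $(4,3)$. It does not settle the space form conjecture in other signatures, and it does not classify the Anosov subgroups of dimension $2$.

\paragraph{Outline of the proof of the Main Theorem.}
The isotropic $3$-planes transverse to a given one have coordinates $(u,z)\in\R^3\times\R^3$. Transverse planes have different $u$-coordinates, so the part of the limit set lying in this chart embeds in $\R^3$. If $\vcd(\Ga)\geq3$, we can choose the chart so that a compact part of the limit set bounds a domain $D\subset\R^3$.

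The chart is a two-step nilpotent group, on which the form $du_1\wedge du_2\wedge du_3$ has a \emph{left-invariant} primitive. Under the Levi factor $\GL_3(\R)$, this primitive scales by the determinant, exactly as the volume does. The Anosov property lets us cover $\partial D$ by small ellipsoids, on each of which the limit set looks uniformly bounded after rescaling. We interpolate the coordinate $z$ over these ellipsoids, and the primitive becomes a vector field of divergence $3$ near $\partial D$. Its outward flux is about $3\vol(D)$. By the scaling property, the flux is also bounded by a constant times the volume of a thin layer inside $D$. Hence $\vol(D)=0$, which is absurd.

Several ingredients have classical sources. The use of invariant forms to bound cycles in nilpotent groups is in the spirit of Gromov \cite{Gro}, and the interpolation is modelled on Whitney's extension \cite{Whi}. Coverings of Anosov limit sets by ellipsoids appear in the work of Pozzetti, Sambarino and Wienhard \cite{PSW}. Lemma~\ref{lem:transversal} is a strict form of the one-point extension of contractions between spheres \cite{Val}.

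\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} describes two models for the space of isotropic $3$-planes and collects the results that we quote. Section~\ref{sec:proof} proves that limit sets enclose no volume, and then deduces the Main Theorem and its corollaries.

\section{Preliminaries and preparatory results}\label{sec:prelim}

\subsection{A chart on the space of isotropic planes}

We write $\R^{4,3}=\R^3\oplus\R\oplus\R^3$, with quadratic form
\[
Q(a,t,b)=t^2-2\,a\cdot b .
\]
We identify $\PO(4,3)$ with $G=\SO(4,3)$. This group acts transitively on the compact manifold $\F$ of isotropic $3$-planes. Two planes $V,W\in\F$ are \emph{transverse} if $V\cap W^\perp=\{0\}$. Since $W^\perp/W$ is positive definite, this is equivalent to $V\cap W=\{0\}$. A subset of $\F$ is \emph{transverse} if its points are pairwise transverse.

Let $\eta=\{(0,0,b):b\in\R^3\}$, let $P<G$ be its stabilizer, and let $\N\subset\F$ be the open set of planes transverse to $\eta$. A plane in $\N$ is a graph $\{(a,\,u\cdot a,\,Ma):a\in\R^3\}$, and isotropy means that the symmetric part of the matrix $M$ is $\frac12uu^T$. Therefore
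\[
(u,z)\longmapsto \Big\{\big(a,\ u\cdot a,\ \tfrac12(u\cdot a)\,u+z\times a\big): a\in\R^3\Big\}
\]
is a diffeomorphism from $\R^3\times\R^3$ onto $\N$. We write $(u_x,z_x)$ for the coordinates of $x\in\N$, and $o$ for the plane with coordinates $(0,0)$. For $x,y\in\N$, put
\begin{equation}\label{eq:UZ}
U(x,y)=u_y-u_x,\qquad Z(x,y)=z_y-z_x+\tfrac12\,u_x\times u_y .
\end{equation}
Thus $y$ has coordinates $(U(o,y),Z(o,y))$.

For $g\in\GL_3(\R)$, put $\cof(g)=\det(g)\,g^{-T}$. We shall use the identities
\begin{equation}\label{eq:cof}
(ga)\times(gb)=\cof(g)(a\times b),\qquad (g^{-T}a)\times(\cof(g)\,b)=g(a\times b).
\end{equation}
Finally, let $\ell:P\to\GL_3(\R)$ be the homomorphism given by restriction to $\eta\simeq\R^3$.

\begin{lem}\label{lem:chart}
Let $x,y\in\N$.
\begin{enumerate}
\item[(1)] The planes $x$ and $y$ are transverse if and only if $U(x,y)\cdot Z(x,y)\neq0$. In particular, $u$ is injective on every transverse subset of $\N$.
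\item[(2)] The group $P$ acts transitively on $\N$, and for all $p\in P$,
\[
U(px,py)=\ell(p)\,U(x,y),\qquad Z(px,py)=\cof(\ell(p))\,Z(x,y).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $U=U(x,y)$ and $Z=Z(x,y)$. The two graphs meet above $a\in\R^3$ exactly when
\[
U\cdot a=0\quad\text{and}\quad \tfrac12(u_x\cdot a)\,U+(z_y-z_x)\times a=0 .
\]
If $U\cdot a=0$, then $(u_x\times u_y)\times a=(u_x\times U)\times a=(u_x\cdot a)\,U$. So the two equations are equivalent to $U\cdot a=0$ and $Z\times a=0$. They have a nonzero solution if and only if $U\cdot Z=0$. This proves (1).

For $v,w\in\R^3$ and $g\in\GL_3(\R)$, the following maps belong to $P$:
\begin{align*}
n_{v,w}(a,t,b)&=\big(a,\ t+v\cdot a,\ b+tv+\tfrac12(v\cdot a)v+w\times a\big),\\
m_g(a,t,b)&=(g^{-T}a,\ t,\ gb).
\end{align*}
They satisfy $\ell(n_{v,w})=I$ and $\ell(m_g)=g$, and they act on $\N$ by
\[
n_{v,w}(u,z)=\big(u+v,\ z+w+\tfrac12\,u\times v\big),\qquad m_g(u,z)=(gu,\ \cof(g)z).
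\]
The formulas in (2) hold for these elements by \eqref{eq:UZ} and \eqref{eq:cof}. The $n_{v,w}$ act transitively on $\N$. An element of $P$ fixing $o$ preserves the three summands of $\R^{4,3}$ and has determinant $1$, so it is one of the $m_g$. Hence the elements above generate $P$.
\end{proof}

It follows that $G$ acts transitively on the space of transverse pairs in $\F$.

\subsection{Common transversals}

The next lemma finds a single chart that contains a given transverse set. We use the following result.

\begin{prop}[{\cite[Prop.~1.10]{DGK}}]\label{prop:sign}
Let $\Lambda$ be a closed connected set of pairwise non-orthogonal isotropic lines in $\R^{p,q}$, with more than one point. Then $\Lambda$ lifts to a cone in $\R^{p,q}\setminus\{0\}$ on which all inner products of non-collinear vectors have the same sign.
\end{prop}

\begin{lem}\label{lem:transversal}
Let $\Lambda\subset\F$ be a compact connected transverse set with more than one point. Then either $\Lambda$ is homeomorphic to $\Sph^3$, or some plane in $\F$ is transverse to every point of $\Lambda$.
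\end{lem}

\begin{proof}
In this proof we identify $\R^{4,3}$ with $\Hq\oplus\im\Hq$, where $\Hq$ denotes the quaternions, and $Q$ with the form $|w|^2-|y|^2$. An isotropic $3$-plane is the graph of an isometric embedding $\im\Hq\to\Hq$, which extends uniquely to an element of $\SO(4)$. So it has the form
\[
V_{l,r}=\{(ly\bar r,\,y):y\in\im\Hq\},
\]
for a pair of unit quaternions $(l,r)$ that is unique up to a common sign.

The planes $V_{l,r}$ and $V_{l',r'}$ intersect nontrivially if and only if the equation $(\bar l'l)\,y=y\,(\bar r'r)$ has a nonzero imaginary solution. A nonzero solution in $\Hq$ exists exactly when the unit quaternions $\bar l'l$ and $\bar r'r$ have the same real part. In that case the solutions form a real subspace of dimension at least $2$, which meets $\im\Hq$ nontrivially. Hence
\begin{equation}\label{eq:lr}
V_{l,r}\text{ and }V_{l',r'}\text{ are transverse}\iff \inp{l,l'}\neq\inp{r,r'} .
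\end{equation}
Thus $\F$ is the space of isotropic lines of the form $|l|^2-|r|^2$ on $\Hq\oplus\Hq$, and transversality is non-orthogonality.

Apply Proposition~\ref{prop:sign}. The criterion \eqref{eq:lr} is symmetric in $l$ and $r$, so we may assume that $\Lambda$ lifts to a set $\widetilde\Lambda\subset\Sph^3\times\Sph^3$ such that
\begin{equation}\label{eq:neg}
\inp{l,l'}<\inp{r,r'}\quad\text{for all distinct }(l,r),(l',r')\in\widetilde\Lambda .
\end{equation}
The lift is continuous, because it is determined locally by the sign of the pairing with one other point. So $\widetilde\Lambda$ is compact and homeomorphic to $\Lambda$. By \eqref{eq:neg}, the projection $(l,r)\mapsto l$ is injective on $\widetilde\Lambda$. If its image is $\Sph^3$, we are done. Otherwise, choose $l_0\in\Sph^3$ outside the image.

Let $\mathcal C\subset\Hq\oplus\Hq$ be the convex hull of $\widetilde\Lambda$, which is compact. Expanding a convex combination and using \eqref{eq:neg}, we get $|l|<|r|$ for all $(l,r)\in\mathcal C\setminus\widetilde\Lambda$. On $\widetilde\Lambda$ we have $\inp{l_0,l}<1=|r|$. So $r$ does not vanish on $\mathcal C$, and the function
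\[
F(l,r)=|r|-\inp{l_0,l}
\]
is positive on $\mathcal C$ and differentiable near $\mathcal C$. Let $(l_1,r_1)$ be a minimum point of $F$ on $\mathcal C$, and put $r_0=r_1/|r_1|$. The derivative of $F$ at $(l_1,r_1)$ in the direction of any $(l,r)\in\mathcal C$ is nonnegative. This says that
\[
\inp{r_0,r}-\inp{l_0,l}\ \geq\ F(l_1,r_1)>0 .
\]
By \eqref{eq:lr}, the plane $V_{l_0,r_0}$ is transverse to every point of $\Lambda$.
\end{proof}

\subsection{$P_3$-Anosov representations}

The singular values of $g\in G$ have the form $e^{\mu_1},e^{\mu_2},e^{\mu_3},1,e^{-\mu_3},e^{-\mu_2},e^{-\mu_1}$ with $\mu_1\geq\mu_2\geq\mu_3\geq0$. The Cartan projection of $g$ is $\mu(g)=(\mu_1,\mu_2,\mu_3)$. Let $\Ga$ be a finitely generated group, with a word metric $d$ and word length $|\cdot|$.

\begin{defn}\label{def:anosov}
A representation $\rho:\Ga\to G$ is \emph{$P_3$-Anosov} if there are constants $c,C>0$ such that $\mu_3(\rho(\ga))\geq c|\ga|-C$ for all $\ga\in\Ga$.
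\end{defn}

By \cite{KLP18,BPS}, this is equivalent to the original definition. The same holds for any parabolic subgroup, with $\mu_3$ replaced by the corresponding simple roots.

\begin{theo}[\cite{KLP17,KLP18,BPS}]\label{theo:anosov}
Let $\rho:\Ga\to G$ be $P_3$-Anosov. Then $\Ga$ is word hyperbolic, and there is a continuous $\rho$-equivariant map $\xi:\bd\Ga\to\F$ with the following properties.
\begin{enumerate}
\item[(1)] If $x\neq y$, then $\xi(x)$ and $\xi(y)$ are transverse.
\item[(2)] If $\ga_j\to b\in\bd\Ga$ and $\ga_j^{-1}\to a\in\bd\Ga$, then $\rho(\ga_j)$ converges to the constant map $\xi(b)$, uniformly on compact sets of planes transverse to $\xi(a)$.
\end{enumerate}
\end{theo}

\subsection{Cohomological dimension}

We denote \v Cech cohomology by $\check H^*$.

\begin{theo}[Bestvina--Mess \cite{BM}]\label{theo:BM}
Let $\Ga$ be a torsion-free word hyperbolic group of cohomological dimension $n\geq2$. Then $\dim\bd\Ga=n-1$ and $\check H^{n-1}(\bd\Ga;\Z)\neq0$.
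\end{theo}

We also use Alexander duality in the following form. If $K\subset\R^3$ is compact and nonempty, then $\check H^j(K;\Z)=0$ for $j\geq3$, and $\check H^2(K;\Z)\neq0$ if and only if $\R^3\setminus K$ has a bounded component.

\section{Limit sets enclose no volume}\label{sec:proof}

The Main Theorem rests on the following statement.

\begin{prop}\label{prop:key}
Let $\rho:\Ga\to G$ be $P_3$-Anosov, with boundary map $\xi$. Let $S\subset\bd\Ga$ be a nonempty closed set such that $\xi(S)\subset\N$. Then the complement of $u(\xi(S))$ in $\R^3$ has no bounded component.
\end{prop}

We keep these hypotheses in Sections~\ref{sec:ellipsoids} and~\ref{sec:flux}. For $x,y\in S$, we abbreviate $u_x=u_{\xi(x)}$ and $z_x=z_{\xi(x)}$, and we do the same for $U(x,y)$ and $Z(x,y)$. We put $K=\{u_x:x\in S\}$, which is compact.

\subsection{Covering by ellipsoids}\label{sec:ellipsoids}

For each $x\in S$, fix a geodesic ray $(\ga_n^x)_{n\geq0}$ in $\Ga$ from the identity $e$ to $x$. Since ideal triangles are uniformly thin, there is a constant $\delta$ with the following property. For any distinct $x,y\in S$, there is an integer $s=s(x,y)\geq0$ such that
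\begin{equation}\label{eq:split}
\begin{gathered}
d(\ga_n^x,\ga_n^y)\leq\delta\quad\text{for all } n\leq s,\\
\ga_s^x\text{ lies within distance $\delta$ of a geodesic line from $x$ to $y$.}
\end{gathered}
\end{equation}

\begin{lem}\label{lem:compact}
The pairs $\rho(\ga_n^x)^{-1}\cdot(\eta,\xi(x))$, for $x\in S$ and $n\geq0$, lie in a compact subset of the space of transverse pairs.
\end{lem}

\begin{proof}
Take a sequence $\ga_j=\ga_{n_j}^{x_j}$. After extraction, $x_j\to x\in S$. If $(n_j)$ is bounded, we may assume that $\ga_j$ is constant. The pairs then converge to a translate of the transverse pair $(\eta,\xi(x))$.

Otherwise we may assume that $n_j\to\infty$, so that $\ga_j\to x$, and also that $\ga_j^{-1}\to a$ and $\ga_j^{-1}x_j\to b$. There is a geodesic from $\ga_j^{-1}$ to $\ga_j^{-1}x_j$ through $e$, so $a\neq b$. Since $\eta$ is transverse to $\xi(x)$, Theorem~\ref{theo:anosov}(2) gives $\rho(\ga_j)^{-1}\eta\to\xi(a)$. So the pairs converge to $(\xi(a),\xi(b))$, which is transverse.
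\end{proof}

The group $G$ acts transitively on transverse pairs. By Lemma~\ref{lem:compact}, we can therefore choose elements $k_n^x$ in a fixed compact subset of $G$ such that
\[
k_n^x\cdot(\eta,o)=\rho(\ga_n^x)^{-1}\cdot(\eta,\xi(x)).
\]
Define
\[
p_n^x=\rho(\ga_n^x)\,k_n^x\in P,\qquad g_n^x=\ell(p_n^x)\in\GL_3(\R).
\]
Then $p_n^x\,o=\xi(x)$. By Lemma~\ref{lem:chart}(2), for every $y\in S$ the plane $(p_n^x)^{-1}\xi(y)$ has coordinates
\begin{equation}\label{eq:rescaled}
\big((g_n^x)^{-1}U(x,y),\ \cof(g_n^x)^{-1}Z(x,y)\big).
\end{equation}

\begin{lem}\label{lem:estimates}
The matrices $g_n^x$ satisfy the following estimates.
\begin{enumerate}
\item[(1)] For each $R\geq0$ there is a constant $C_R$ such that $d(\ga_n^x,\ga_n^y)\leq R$ implies
\[
\|(g_n^x)^{-1}g_n^y\|\leq C_R,\qquad |(g_n^x)^{-1}U(x,y)|\leq C_R,\qquad |\cof(g_n^x)^{-1}Z(x,y)|\leq C_R .
\]
\item[(2)] The quantity $\varepsilon(m)=\sup_{x\in S,\,s\geq0}\|(g_s^x)^{-1}g_{s+m}^x\|$ tends to $0$ as $m\to\infty$.
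\item[(3)] There is a constant $c_0>0$ such that $|(g_s^x)^{-1}U(x,y)|\geq c_0$ whenever $x\neq y$ and $s=s(x,y)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The element
\[
q=(p_n^x)^{-1}p_n^y=(k_n^x)^{-1}\,\rho\big((\ga_n^x)^{-1}\ga_n^y\big)\,k_n^y
\]
belongs to the closed subgroup $P$ and to a compact subset of $G$ that depends only on $R$. So $\ell(q)$ is bounded, and $qo=(p_n^x)^{-1}\xi(y)$ lies in a compact subset of $\N$. We conclude by \eqref{eq:rescaled}.

(2) Take sequences $x_j\in S$, $s_j\geq0$ and $m_j\to\infty$. Put
\[
\beta_j=(\ga_{s_j}^{x_j})^{-1}\ga_{s_j+m_j}^{x_j},\qquad k_j=k_{s_j}^{x_j},\qquad k_j'=k_{s_j+m_j}^{x_j},\qquad q_j=k_j^{-1}\rho(\beta_j)k_j' .
\]
Then $q_j=(p_{s_j}^{x_j})^{-1}p_{s_j+m_j}^{x_j}$ belongs to $P$ and fixes $o$. It suffices to show that $\ell(q_j)\to0$ along a subsequence.

Since $|\beta_j|=m_j\to\infty$, we may assume that $\beta_j\to b$, $\beta_j^{-1}\to a$, $k_j\to k$ and $k_j'\to k'$. We may also assume that $y_j=(\ga_{s_j+m_j}^{x_j})^{-1}x_j$ converges to a point $y$. There is a geodesic from $\beta_j^{-1}$ to $y_j$ through $e$, so $a\neq y$. Hence $k'o=\lim\xi(y_j)=\xi(y)$ is transverse to $\xi(a)$. By Theorem~\ref{theo:anosov}(2), the maps $q_j$ converge uniformly on a neighbourhood of $o$ to a constant map. The constant is $o$, because $q_jo=o$. By Lemma~\ref{lem:chart}(2), $q_j$ acts on the coordinate $u$ by the linear map $\ell(q_j)$. So $\ell(q_j)\to0$.

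(3) Let $\ga=\ga_s^x$. By \eqref{eq:split}, the points $\ga^{-1}x$ and $\ga^{-1}y$ are joined by a geodesic passing within distance $\delta$ of $e$. Such pairs form a compact set of pairs of distinct points of $\bd\Ga$. Therefore
\[
\big(o,\ (p_s^x)^{-1}\xi(y)\big)=(k_s^x)^{-1}\cdot\big(\xi(\ga^{-1}x),\ \xi(\ga^{-1}y)\big)
\]
lies in a fixed compact set of transverse pairs. By (1) with $R=\delta$, the second plane also lies in a fixed compact subset of $\N$. By Lemma~\ref{lem:chart}(1), its coordinates \eqref{eq:rescaled} lie in a fixed compact subset of $\{(u,z):u\cdot z\neq0\}$. So the first coordinate is bounded away from $0$.
\end{proof}

Let $A=C_0+1$, where $C_0$ is the constant of Lemma~\ref{lem:estimates}(1) for $R=0$. Let $B(r)\subset\R^3$ be the closed ball of radius $r$ about the origin. For each $n$, choose a set $X_n\subset S$ that is mapped bijectively by $x\mapsto\ga_n^x$ onto $\{\ga_n^y:y\in S\}$. This set is finite. For $x\in X_n$, define the ellipsoid
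\[
E_n^x=u_x+g_n^x\,B(2A).
\]

\begin{lem}\label{lem:cover}
There are constants $N_0$ and $R$, independent of $n$, such that the following hold.
\begin{enumerate}
\item[(1)] The smaller ellipsoids $u_x+g_n^xB(A)$, for $x\in X_n$, cover $K$.
\item[(2)] The largest diameter of the $E_n^x$, for $x\in X_n$, tends to $0$ as $n\to\infty$.
\item[(3)] If $x,y\in X_n$ and $E_n^x\cap E_n^y\neq\varnothing$, then $d(\ga_n^x,\ga_n^y)\leq R$.
\item[(4)] Each point of $\R^3$ lies in $E_n^x$ for at most $N_0$ elements $x\in X_n$.
\end{enumerate}
\end{lem}

\begin{proof}
Given $y\in S$, choose $x\in X_n$ with $\ga_n^x=\ga_n^y$. Then $|(g_n^x)^{-1}(u_y-u_x)|\leq C_0$, which proves (1). The matrices $g_0^x=\ell(k_0^x)$ are bounded and $\|g_n^x\|\leq\|g_0^x\|\,\varepsilon(n)$, which proves (2).

For (3), we may assume that $x\neq y$. Let $s=s(x,y)$. If $s\geq n$, then $d(\ga_n^x,\ga_n^y)\leq\delta$. Suppose that $s<n$. Since the ellipsoids meet, $U(x,y)=g_n^xa-g_n^ya'$ for some $a,a'\in B(2A)$. The three parts of Lemma~\ref{lem:estimates} give
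\begin{align*}
c_0\leq|(g_s^x)^{-1}U(x,y)|
&\leq 2A\,\|(g_s^x)^{-1}g_n^x\|+2A\,\|(g_s^x)^{-1}g_s^y\|\,\|(g_s^y)^{-1}g_n^y\|\\
&\leq 2A(1+C_\delta)\,\varepsilon(n-s).
\end{align*}
Hence $n-s$ is bounded by a constant $m_0$, and $d(\ga_n^x,\ga_n^y)\leq\delta+2m_0$. We take $R=\delta+2m_0$.

Finally, $x\mapsto\ga_n^x$ is injective on $X_n$. So (4) follows from (3), with $N_0$ the number of elements in a ball of radius $R$ in $\Ga$.
\end{proof}

\subsection{A vector field of constant divergence}\label{sec:flux}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Suppose that $D$ is a bounded component of $\R^3\setminus K$. It is open and nonempty, and $\partial D\subset K$. We make a construction for each $n$, mostly omitting $n$ from the notation, so that $g^x=g_n^x$ and $E^x=E_n^x$. The symbol $O(1)$ denotes a scalar, vector or matrix bounded independently of $n$ and of the point $u\in\R^3$.

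\medskip
\noindent\emph{Step 1: a partition of unity and a cutoff function.}
Fix a smooth function $\phi:\R^3\to[0,1]$ equal to $1$ on $B(A)$ and supported in $B(2A)$. For $x\in X_n$, put
\[
\phi_x(u)=\phi\big((g^x)^{-1}(u-u_x)\big),\qquad \sigma=\sum_{x\in X_n}\phi_x,\qquad \mathcal O_n=\{\sigma>0\}.
\]
The function $\phi_x$ is supported in $E^x$, and $\sigma\geq1$ on $K$ by Lemma~\ref{lem:cover}(1). The functions $\varphi_x=\phi_x/\sigma$ form a smooth partition of unity on the open set $\mathcal O_n$.

Fix a smooth function $\kappa:\R\to[0,1]$ equal to $1$ on $(-\infty,\frac13]$ and to $0$ on $[\frac23,\infty)$. Define
\[
f_n=\begin{cases}\kappa\circ\sigma&\text{on }D,\\ 0&\text{outside }D.\end{cases}
\]
Since $\kappa\circ\sigma$ vanishes near $K\supset\partial D$, the function $f_n$ is smooth with compact support in $D$. It equals $1$ on $D\setminus\mathcal O_n$. Its gradient is supported in $D\cap T_n$, where $T_n=\{\frac13\leq\sigma\leq\frac23\}$ is a compact subset of $\mathcal O_n$.

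\medskip
\noindent\emph{Step 2: the vector field.}
For $x\in X_n$, consider the affine vector field
\[
\zeta_x(u)=z_x-\tfrac12\,u_x\times u .
\]
It satisfies $\curl\zeta_x=-u_x$. Using \eqref{eq:UZ} and $u_x\times u_y=u_x\times U(x,y)$, we get
\begin{equation}\label{eq:diff}
\zeta_y(u)-\zeta_x(u)=Z(x,y)-\tfrac12\,U(x,y)\times(u-u_x).
\end{equation}
On $\mathcal O_n$, define
\[
\zeta=\sum_{y\in X_n}\varphi_y\,\zeta_y,\qquad Y(u)=u+\curl\zeta(u).
\]
The field $\zeta\times\nabla f_n$ has compact support in $\mathcal O_n$, and its divergence is $\nabla f_n\cdot\curl\zeta$. So this function has integral zero. Integrating by parts in the remaining term gives
\begin{equation}\label{eq:flux}
\int_{\mathcal O_n}\nabla f_n\cdot Y=\int_{\R^3}\nabla f_n\cdot u=-3\int_{\R^3}f_n .
\end{equation}

\medskip
\noindent\emph{Step 3: the flux density is bounded.}
We claim that $\nabla f_n\cdot Y=O(1)$. It suffices to consider a point $u\in D\cap T_n$. Let $I=\{y\in X_n:u\in E^y\}$. Fix $x\in I$ and put $g=g^x$. Since $\sum\varphi_y=1$ and $\sum\nabla\varphi_y=0$, we have
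\begin{equation}\label{eq:Y}
Y(u)=\sum_{y\in I}\varphi_y(u)\,(u-u_y)+\sum_{y\in I}\nabla\varphi_y(u)\times\big(\zeta_y(u)-\zeta_x(u)\big).
\end{equation}
By Lemma~\ref{lem:cover}, the set $I$ has at most $N_0$ elements, and Lemma~\ref{lem:estimates}(1) applies to both $(x,y)$ and $(y,x)$ for every $y\in I$. In particular, $g^{-1}g^y$ and $(g^y)^{-1}g$ are $O(1)$. It follows that
\[
u-u_y=g\,O(1),\qquad \nabla\phi_y(u)=g^{-T}O(1).
\]
Since $\sigma(u)\geq\frac13$, we deduce that
\[
\nabla\varphi_y(u)=g^{-T}O(1),\qquad \nabla f_n(u)=g^{-T}O(1).
\]
We also have $U(x,y)=g\,O(1)$ and $Z(x,y)=\cof(g)\,O(1)$. Equation \eqref{eq:diff} and the first identity in \eqref{eq:cof} now give
\[
\zeta_y(u)-\zeta_x(u)=\cof(g)\,O(1).
\]
By the second identity in \eqref{eq:cof}, every term of \eqref{eq:Y} has the form $g\,O(1)$. Hence
\[
\nabla f_n(u)\cdot Y(u)=\big(g^{-T}O(1)\big)\cdot\big(g\,O(1)\big)=O(1),
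\]
as claimed.

\medskip
\noindent\emph{Step 4: conclusion.}
By \eqref{eq:flux} and Step 3, there is a constant $C$, independent of $n$, such that
\[
3\vol(D\setminus\mathcal O_n)\ \leq\ 3\int_{\R^3}f_n\ \leq\ C\,\vol(D\cap\mathcal O_n).
\]
Every point of $D$ is at positive distance from $K$. By Lemma~\ref{lem:cover}(2), it lies outside $\mathcal O_n$ for all large $n$. Since $D$ is bounded, dominated convergence gives $\vol(D\cap\mathcal O_n)\to0$. Letting $n\to\infty$, we obtain $\vol(D)=0$. This is impossible, because $D$ is open and nonempty.
\end{proof}

\begin{rem}
The proof does not require $K$ to have measure zero or any regularity, since only the part of $\mathcal O_n$ inside $D$ enters the estimate. On the other hand, the group action is essential. By \eqref{eq:lr}, the planes $V_{l,1}$ form a smooth transverse $3$-sphere, whose projection to $\R^3$ has nonempty interior.
\end{rem}

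\subsection{Proof of the Main Theorem and its corollaries}

\begin{proof}[Proof of the Main Theorem]
The kernel of $\rho$ is finite. Passing to the image and using Selberg's lemma, we may assume that $\Ga$ is torsion-free; this does not change its boundary. By Theorem~\ref{theo:BM}, it suffices to prove that $\cd(\Ga)\leq2$. Suppose that $\cd(\Ga)\geq3$.

By the theorems of Grushko and Stallings, $\Ga$ is the free product of a free group and finitely many one-ended groups. One of the one-ended factors has cohomological dimension at least $3$. It is a retract of $\Ga$, hence undistorted, so the restriction of $\rho$ to it satisfies Definition~\ref{def:anosov}. We may therefore assume that $\Ga$ is one-ended. Then $\Lambda=\xi(\bd\Ga)$ is a compact connected transverse set homeomorphic to $\bd\Ga$, and Lemma~\ref{lem:transversal} leaves two cases.

Suppose first that some plane is transverse to every point of $\Lambda$. After conjugating $\rho$, we may assume that this plane is $\eta$, so that $\Lambda\subset\N$. By Lemma~\ref{lem:chart}(1), the compact set $K=u(\Lambda)\subset\R^3$ is homeomorphic to $\bd\Ga$. By Theorem~\ref{theo:BM}, we have $\check H^j(K;\Z)\neq0$ for $j=\cd(\Ga)-1\geq2$. By Alexander duality, $j=2$ and $\R^3\setminus K$ has a bounded component. This contradicts Proposition~\ref{prop:key} with $S=\bd\Ga$.

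Suppose now that $\bd\Ga$ is homeomorphic to $\Sph^3$. Choose $x_0\in\bd\Ga$ and conjugate $\rho$ so that $\xi(x_0)=\eta$. The map
\[
u\circ\xi:\bd\Ga\setminus\{x_0\}\longrightarrow\R^3
\]
is continuous and injective. By invariance of domain, it is a homeomorphism onto an open set. Let $S$ be the preimage of a round $2$-sphere contained in this open set. Then $S$ is compact, $\xi(S)\subset\N$, and $u(\xi(S))$ bounds a ball. This again contradicts Proposition~\ref{prop:key}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:g2}]
Let $\beta$ be the long simple root of $\Gt$. The weights of the representation $\R^{4,3}$ are $0$ and the short roots $\pm\alpha$, $\pm(\alpha+\beta)$ and $\pm(2\alpha+\beta)$. On the positive Weyl chamber, the third largest of these is $\alpha$. So, for compatible Cartan decompositions, the restriction of $\mu_3$ to $\Gt$ is $\alpha$ evaluated on the Cartan projection of $\Gt$. A $P_\alpha$-Anosov representation into $\Gt$ is therefore $P_3$-Anosov in $\PO(4,3)$, and the Main Theorem applies.
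\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:sl7}]
We may assume that the group is infinite. It then contains an element whose eigenvalues have pairwise distinct moduli. Since this element preserves a nondegenerate quadratic form, exactly three of its eigenvalues have modulus greater than $1$, and the corresponding eigenlines span an isotropic $3$-plane. So the form has signature $(4,3)$ up to sign, and the group is conjugate into $G$. The Anosov gap between the third and fourth singular values is the condition of Definition~\ref{def:anosov}. We conclude by the Main Theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:h42}]
The group $H$ is locally isomorphic to $\SO(4,2)$, and $\mu(H)$ is the wall $\{\mu_3=0\}$ of the Weyl chamber. The distance from $\mu(\ga)$ to $\mu(H)$ is thus $\mu_3(\ga)$. So a sharply embedded subgroup is $P_3$-Anosov, and the Main Theorem gives the first assertion. By \cite{KT}, a discrete subgroup acting properly and cocompactly on $\Hyp^{4,2}$ is sharply embedded and has virtual cohomological dimension $4$. Hence there is no such subgroup.
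\end{proof}

\end{document}
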